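\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{teo}{Theorem}
\newtheorem{Definition}{Definition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Corollary}{Corollary}
\newtheorem{Proposition}{Proposition}
\newtheorem{Remark}{Remark}
\newtheorem{Assumption}{A}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\DeclareMathOperator*{\essinf}{ess\,inf}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1 - }}

\begin{document}

\title{Optimal regularity for the fully nonlinear two-phase membrane problem and for the vectorial obstacle problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove that solutions to the fully nonlinear two-phase membrane problem are of class $C^{1,1}$, which is optimal. In the plane, the result holds for every uniformly elliptic operator. In higher dimensions, it holds for a class of convex and concave operators containing the Pucci operators and the Bellman operators with strictly convex control set. We replace the equation by a pair of differential inequalities and follow the averaged Hessian across scales; a Lyapunov function built from its minors takes the place of the Alt--Caffarelli--Friedman formula. The same strategy yields $C^{1,1}$-regularity for the system $\Delta\mathbf u=\mathbf u/|\mathbf u|$, a question left open by Andersson, Shahgholian, Uraltseva and Weiss.
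\end{abstract}

\section{Introduction}\label{sec_intro}

We consider the two-phase membrane problem
\begin{equation}\label{eq_main}
\begin{split}
F(D^2u)&=f_+(x)\quad\mbox{in}\quad\{u>0\}\cap B_1,\\
F(D^2u)&=f_-(x)\quad\mbox{in}\quad\{u<0\}\cap B_1,
\end{split}
\end{equation}
where $B_1\subset\R^d$, $d\geq2$, the operator $F$ is uniformly elliptic on the space $S(d)$ of symmetric matrices, and $f_+>f_-$ are H\"older continuous. A solution is a bounded function in $W^{2,d}_{\rm loc}(B_1)$ for which \eqref{eq_main} holds almost everywhere. Our goal is an interior bound for $D^2u$. Nothing better can be expected, since the right-hand side jumps across the interface.

When $F$ is the Laplacian, \eqref{eq_main} describes an elastic membrane subject to different loads above and below a fixed level. When $F$ is convex, it is a Bellman equation whose running cost changes with the sign of the value function. In both cases the interface is a free boundary. A bounded right-hand side gives, at best, a Hessian of bounded mean oscillation. Removing the remaining logarithm requires the sign of the jump: Andersson and Weiss \cite{AW} found planar solutions to $\Delta u=-\chi_{\{u>0\}}$ which are not $C^{1,1}$.

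For the Laplacian, the problem was introduced by Weiss \cite{Weiss}. The $C^{1,1}$-estimate is due to Uraltseva \cite{Ural}, and Shahgholian \cite{Shah} extended it to a class of semilinear equations. It is the starting point of the analysis of branch points in \cite{SUW}. Both proofs apply the monotonicity formula of Alt, Caffarelli and Friedman \cite{ACF}, or a variant of it, to the positive and negative parts of $\partial_eu$. No such formula is available for fully nonlinear operators.

A second line of work tracks the quadratic part of a solution as the scale decreases. In \cite{ASW} this method describes the singularities of the unstable obstacle problem, and in \cite{ALS} it gives optimal regularity for the no-sign obstacle problem. Indrei, Minne and Nurbekyan \cite{IMN} use $L^2$-projections onto harmonic polynomials to treat scalar semilinear equations, including two-phase problems with non-Lipschitz coefficients. These arguments use the linearity of the Laplacian.

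In the fully nonlinear setting, Figalli and Shahgholian \cite{FS} prove $C^{1,1}$-regularity when $F(D^2u)=1$ in an unknown open set and $D^2u$ is bounded outside of it; see also \cite{IM}. The double obstacle problem and the problem of two ordered membranes are studied in \cite{LP} and \cite{CDV}. These results do not cover \eqref{eq_main}, in which there is no obstacle and neither phase carries an a priori Hessian bound. As far as we know, the optimal regularity for \eqref{eq_main} was open even for the Pucci operators in the plane.

Our point of departure comes from free transmission problems. Huaroto, Pimentel, Rampasso and \'Swi\k{e}ch \cite{HPRS} study a degenerate equation whose law depends on the sign of the solution. They trade it for two inequalities which hold in the whole domain and do not see the interface, and then run a perturbation argument which is uniform in the affine function subtracted at each scale. In our case $D^2u=0$ almost everywhere on $\{u=0\}$, so the corresponding inequalities are
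\begin{equation}\label{eq_ineq}
-C_0\leq F(D^2u)\leq C_0\quad\mbox{in }B_1.
\end{equation}
For convex operators they give a log-Lipschitz gradient; see \cite{CH,PS}. We use them to obtain compactness which is uniform in the \emph{quadratic} polynomial subtracted at each scale. When this polynomial is large it determines the two phases, and the limiting problem has a known interface. Our main result is obtained from the analysis of these limits.

\begin{teo}[Optimal regularity]\label{teo_main}
Let $u$ be a solution to \eqref{eq_main} with $\|u\|_{L^\infty(B_1)}\leq C_0$, and let Assumptions A\ref{a_ell} and A\ref{a_f} below be in force. If $d\geq3$, assume also that $F$, or $M\mapsto-F(-M)$, satisfies A\ref{a_rank}. Then $u\in C^{1,1}_{\rm loc}(B_1)$ and
\[
\|D^2u\|_{L^\infty(B_{1/2})}\leq C,
\]
where $C=C(d,F,\gamma,\kappa,C_0)$.
\end{teo}

In the plane, only uniform ellipticity is asked of $F$. Assumption A\ref{a_rank} says that $F$ is convex and that, at infinity, it is differentiable along matrices of constant rank. It holds for the maximal Pucci operator and for every Bellman operator with strictly convex control set. In particular, solutions to
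\[
\PP^\pm(D^2u)=\lambda_+\chi_{\{u>0\}}-\lambda_-\chi_{\{u<0\}},\qquad\lambda_++\lambda_->0,
\]
are locally $C^{1,1}$ in every dimension.

The proof distinguishes two ranges of scales around a zero of $u$. In the first one the interface is close to a quadratic cone. The jump makes the averaged Hessian drift in a direction which depends on the linearization of $F$, so there is no fixed Euclidean structure in which to measure its decay. We show that the product of its nonzero eigenvalues decreases in absolute value, whatever the linearization, and we build a Lyapunov function from this fact. In the plane a winding argument gives the same conclusion without linearizing. In the second range the interface is close to a hyperplane. There, a large averaged Hessian can move only by increasing its rank, and this prevents it from escaping to infinity. For two-phase problems of Bernoulli type, compactness and planar topology were used in place of monotonicity formulas in \cite{DS} and \cite{CDS}, respectively.

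The vectorial counterpart of the two-phase membrane problem is
\begin{equation}\label{eq_system}
\Delta\mathbf u=f(x)\frac{\mathbf u}{|\mathbf u|}\chi_{\{\mathbf u\neq0\}}\quad\mbox{in }B_1,\qquad\mathbf u:B_1\to\R^m.
\end{equation}
For $f\equiv1$, Andersson, Shahgholian, Uraltseva and Weiss \cite{ASUW} prove quadratic growth at the points where $\mathbf u$ and $D\mathbf u$ vanish, and study the regular part of the free boundary. They leave open whether $D^2\mathbf u$ is locally bounded, and we are not aware of a later answer. The same division into ranges of scales provides one.

\begin{teo}[The vectorial obstacle problem]\label{teo_system}
Let $f\in C^\gamma(B_1)$ be nonnegative, $\gamma\in(0,1)$, and let $\mathbf u\in W^{2,d}_{\rm loc}(B_1;\R^m)$ be a bounded solution to \eqref{eq_system}. Then
\[
\|D^2\mathbf u\|_{L^\infty(B_{1/2})}\leq C\left(\|\mathbf u\|_{L^\infty(B_1)}+\|f\|_{C^\gamma(B_1)}\right),
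\]
where $C=C(d,m,\gamma)$.
\end{teo}

\begin{Remark}\normalfont
For $d\geq3$ we do not know whether convexity alone suffices in Theorem \ref{teo_main}. For instance, the maximum of two linear operators need not satisfy A\ref{a_rank}, and is then covered only in the plane.
\end{Remark}

Section \ref{sec_prelim} contains the assumptions, the known estimates we rely on, and the behavior of the problem under scaling. The two ranges of scales are treated in Sections \ref{sec_cone} and \ref{sec_flat}; the latter ends with the proof of Theorem \ref{teo_main}. We prove Theorem \ref{teo_system} in Section \ref{sec_system}.

\section{Preliminaries}\label{sec_prelim}

We write $a:M=\tr(aM)$, $|M|^2=M:M$ and $P_M(x)=\frac12x\cdot Mx$. The average of $g$ over $B_r$ is $(g)_r$, and $\|g\|_{p,r}:=(|g|^p)_r^{1/p}$ for $p>0$.

\subsection{Main assumptions}

\begin{Assumption}[Uniform ellipticity]\label{a_ell}
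We have $F(0)=0$ and, for some $0<\lambda\leq\Lambda$,
\[
\lambda\tr N\leq F(M+N)-F(M)\leq\Lambda\tr N
\]
whenever $M,N\in S(d)$ and $N\geq0$.
\end{Assumption}

\begin{Assumption}[Source terms]\label{a_f}
For some $\gamma\in(0,1)$ and $\kappa,C_0>0$, we have $\|f_\pm\|_{C^\gamma(B_1)}\leq C_0$ and $f_+-f_-\geq\kappa$.
\end{Assumption}

If $F$ is convex, then $t^{-1}F(t\,\cdot)$ converges locally uniformly, as $t\to\infty$, to a convex function $F^*$ satisfying A\ref{a_ell}. We denote its subdifferential by $\partial F^*$. Every $a\in\partial F^*(A)$ satisfies $\lambda I\leq a\leq\Lambda I$.

\begin{Assumption}[Behavior at infinity]\label{a_rank}
The operator $F$ is convex. Moreover, if $A\neq0$ and $F^*(A)=0$, then $aA=bA$ for all $a,b\in\partial F^*(A)$.
\end{Assumption}

The Pucci operators $\PP^+(M)$ and $\PP^-(M)$ are the maximum and the minimum of $a:M$ over $\lambda I\leq a\leq\Lambda I$. Write $A=A^+-A^-$, with $A^\pm\geq0$ and $A^+A^-=0$. If $a\in\partial\PP^+(A)$, then
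\[
(\Lambda I-a):A^++(a-\lambda I):A^-=0.
\]
All four matrices are nonnegative, so $aA=\Lambda A^+-\lambda A^-$. Thus $\PP^+$ satisfies A\ref{a_rank}.

Next let $F(M)=\sup_{a\in\mathcal A}(a:M-c(a))$, where $c$ is bounded, $\inf c=0$, and $\mathcal A$ is a strictly convex body of positive definite matrices. Then $F^*$ is the support function of $\mathcal A$, so $\partial F^*(A)$ is a point for $A\neq0$ and A\ref{a_rank} holds. Strictly convex bodies are generic in the sense of Baire \cite{Klee}.

\subsection{Auxiliary results}

We use freely that $W^{2,d}_{\rm loc}$-solutions of equations and inequalities with continuous ingredients are viscosity solutions, and that viscosity solutions are stable under locally uniform convergence \cite{CC,CCKS}. For the next statement see \cite[Chapters 6--8]{CC} and \cite{CCKS}. In the plane, the Evans--Krylov theorem is replaced by Nirenberg's theorem \cite{Nir}, \cite[Chapter 4]{FR}.

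\begin{Proposition}[Interior estimates]\label{p_EK}
Let $F$ satisfy A\ref{a_ell}, and let $F$ be convex or $d=2$. Given $g\in L^\infty(B_1)$ and continuous boundary values, the equation $F(D^2h)=g$ has a unique solution $h\in W^{2,d}_{\rm loc}(B_1)\cap C(\overline B_1)$. For every $p\in(1,\infty)$,
\[
\|h\|_{W^{2,p}(B_{1/2})}\leq C\left(\|h\|_{L^\infty(B_1)}+\|g\|_{L^\infty(B_1)}\right).
\]
If $g\in C^\gamma(B_1)$, every bounded viscosity solution satisfies, for some $\alpha\in(0,1)$,
\[
\|h\|_{C^{2,\alpha}(B_{1/2})}\leq C\left(\|h\|_{L^\infty(B_1)}+\|g\|_{C^\gamma(B_1)}\right).
\]
The constants depend only on $d,\lambda,\Lambda$, and on $p$ or $\gamma$, respectively.
\end{Proposition}

The difference $w$ of two solutions whose right-hand sides differ by $g$ satisfies
\begin{equation}\label{eq_pucci}
\PP^-(D^2w)\leq|g|,\qquad\PP^+(D^2w)\geq-|g|.
\end{equation}

\begin{Proposition}[Extremal inequalities]\label{p_KS}
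Let $w\in W^{2,d}_{\rm loc}(B_1)\cap C(\overline B_1)$ and $0<s<t<1$. There are $\alpha,p_0\in(0,1)$, depending on $d,\lambda,\Lambda$, and $C$, depending also on $s,t$, such that the following hold.
\begin{enumerate}
\item[(i)] If \eqref{eq_pucci} holds, then
\[
\|w\|_{L^\infty(B_1)}+\|w\|_{C^\alpha(B_t)}+\|D^2w\|_{p_0,t}\leq C\left(\|w\|_{L^\infty(\partial B_1)}+\|g\|_{d,1}\right).
\]
\item[(ii)] If $\PP^-(D^2w)\leq0$, then $\sup_{B_s}w^-\leq C\|w^-\|_{p_0,t}$. If also $w\geq0$ in $B_t$, then $\|w\|_{p_0,s}\leq C\inf_{B_s}w$.
\item[(iii)] If $d=2$ and \eqref{eq_pucci} holds with $g=0$, then $\det D^2w\leq0$ and
\[
\|w\|_{C^{1,\alpha}(B_t)}+\|w\|_{W^{2,2}(B_t)}\leq C\|w\|_{L^\infty(B_1)}.
\]
Each first derivative of $w$ is a weak solution of a homogeneous, uniformly elliptic equation in divergence form.
\end{enumerate}
\end{Proposition}

Items (i) and (ii) are in \cite[Chapter 9]{GT}, except for the Hessian bound, which is due to Lin \cite{Lin}. For (iii), see \cite{Nir} and \cite[Chapter 12]{GT}. Its last assertion follows by dividing a linear equation $a_{ij}(x)w_{ij}=0$ by $a_{22}$ and differentiating in $x_1$.

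We shall use (iii) as follows. Let $d=2$ and $v\in C^1\cap W^{2,2}_{\rm loc}$, and suppose the difference quotients of $v$ in a direction $\tau$ satisfy \eqref{eq_pucci} with $g=0$. They are bounded in $W^{2,2}_{\rm loc}$, hence converge in this space to $v_\tau$. Therefore (iii) applies to $w=v_\tau$.

\subsection{Scaling properties}

The next estimate is known; see \cite{CH,FS}. We recall its proof, which uses only \eqref{eq_ineq}.

\begin{Proposition}[Quadratic approximation]\label{p_bmo}
Let $F$ be as in Proposition \ref{p_EK}. Let $u\in W^{2,d}_{\rm loc}(B_1)$ satisfy \eqref{eq_ineq} and $|u|\leq C_0$. Move the origin to an arbitrary point of $B_{3/4}$ and set
\[
A(r):=(D^2u)_r.
\]
There is $C=C(d,\lambda,\Lambda,C_0)$ such that $|A(1/8)|\leq C$ and, for $0<s\leq r\leq1/8$,
\begin{gather}
\|D^2u-A(r)\|_{2d,r}+|F(A(r))|\leq C,\label{eq_bmo}\\
\|u-u(0)-Du(0)\cdot x-P_{A(r)}\|_{L^\infty(B_r)}\leq Cr^2,\label{eq_taylor}\\
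|A(r)-A(s)|\leq C\left(1+\log(r/s)\right).\label{eq_log}
\end{gather}
\end{Proposition}

\begin{proof}
The hypotheses on $F$ pass to $t^{-1}F(M+t\,\cdot)$ whenever $t>0$ and $F(M)=0$. After scaling, we may thus assume $|u|\leq1$ and $|F(D^2u)|\leq\delta$ near $\overline B_1$. Let $h$ solve $F(D^2h)=0$ with the boundary values of $u$, and let $T$ be its second order Taylor polynomial at $0$. Then $F(D^2T)=0$, and $|u-T|\leq C\delta+C\rho^{2+\alpha}\leq\rho^2$ in $B_\rho$, for suitable $\rho$ and $\delta$.

By iteration, for each $r$ there is a quadratic polynomial $T_r$ with $F(D^2T_r)=0$ and $|u-T_r|\leq Cr^2$ in $B_r$. The $W^{2,2d}$-estimate for $u-T_r$ gives \eqref{eq_bmo}. Morrey's inequality then gives \eqref{eq_taylor}, and comparing dyadic averages gives \eqref{eq_log}.
\end{proof}

Equation \eqref{eq_main} and these estimates are preserved by $u\mapsto r^{-2}u(r\,\cdot)$, $r\leq1$. Subtracting a large quadratic polynomial changes the operator, and the next lemma describes the possible limits.

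\begin{Lemma}[Tangent operators]\label{l_tangent}
Assume A\ref{a_ell} and A\ref{a_rank}. Let $R_n\to\infty$, $M_n/R_n\to A\neq0$ and $0<\varepsilon_n=o(R_n)$, with $F(M_n)$ bounded. Then $F^*(A)=0$. Suppose that
\[
G_n(N):=\frac{F(M_n+\varepsilon_nN)-F(M_n)}{\varepsilon_n}\longrightarrow G(N)
\]
locally uniformly, and let $\Pi$ be the orthogonal projection onto $\ker A$. Then $G$ is convex, satisfies A\ref{a_ell} and, for every $a\in\partial F^*(A)$,
\begin{equation}\label{eq_split}
G(N)-a:N\quad\mbox{depends only on}\quad\Pi N\Pi.
\end{equation}
\end{Lemma}

\begin{proof}
Only \eqref{eq_split} needs an argument. Fix $N,N'$. By the mean value theorem for convex functions, $G_n(N)-G_n(N')=b_n:(N-N')$, where $b_n$ is a subgradient of $R_n^{-1}F(R_n\,\cdot)$ at a point which tends to $A$. Along a subsequence, $b_n\to b\in\partial F^*(A)$. By A\ref{a_rank}, the symmetric matrix $b-a$ vanishes on the range of $A$, so $b-a=\Pi(b-a)\Pi$. Hence
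\[
G(N)-G(N')-a:(N-N')=(b-a):\Pi(N-N')\Pi.\qedhere
\]
\end{proof}

Replacing $(u,F,f_\pm)$ by $(-u,-F(-\,\cdot),-f_\mp)$ preserves A\ref{a_ell} and A\ref{a_f}. In Sections \ref{sec_cone} and \ref{sec_flat} we therefore assume A\ref{a_rank} when $d\geq3$. In those sections $u$ is as in Theorem \ref{teo_main}, and the origin has been moved to a \emph{zero} of $u$ in $B_{3/4}$. The \emph{data} are $d,F,\gamma,\kappa,C_0$. We shall bound $A(r)$ in terms of the data.

\section{Scales with a conical interface}\label{sec_cone}

Consider the compact sets
\begin{gather*}
\mathcal N:=\left\{A\in S(d):|A|=1,\ \PP^-(A)\leq0\leq\PP^+(A)\right\},\\
\mathcal K:=\{a\in S(d):\lambda I\leq a\leq\Lambda I\}\times\mathcal N.
\end{gather*}
Every $A\in\mathcal N$ has eigenvalues of both signs. For $(a,A)\in\mathcal K$, let $\Gamma_t^a$ be the heat kernel of $\partial_t-a:D^2$, and define
\[
Z(a,A):=\int_{\{P_A>0\}}D^2\Gamma_1^a\,dx.
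\]
By dominated convergence, $Z$ is continuous on $\mathcal K$.

For $A\in S(d)$ with eigenvalues $e_1,\dots,e_d$, and $1\leq k\leq d$, put
\[
\psi_k(A):=\Big(\sum_{i_1<\dots<i_k}e_{i_1}^2\cdots e_{i_k}^2\Big)^{\frac1{2k}},\qquad\psi_{d+1}:=0.
\]
These functions are continuous and positively homogeneous of degree one, with $\psi_k\leq\psi_1=|\cdot|$. Moreover, $\psi_k$ is smooth where it is positive, that is, on matrices of rank at least $k$.

\begin{Lemma}[Sign of the drift]\label{l_sign}
If $(a,A)\in\mathcal K$ and $A$ has rank $k$, then $D\psi_k(A):Z(a,A)>0$.
\end{Lemma}

\begin{proof}
Choose $S$ such that $SS^T=a$ and $S^TAS=\diag(\mu_1,\dots,\mu_k,0,\dots,0)$. The change of variables $x=Sy$ gives
\[
S^TZS=\int_{\{\sum\mu_iy_i^2>0\}}D^2\Big(\prod_{j=1}^d\phi(y_j)\Big)dy,\qquad\phi(t)=\frac{e^{-t^2/4}}{\sqrt{4\pi}}.
\]
By symmetry, this matrix is diagonal. To find the sign of its $i$-th entry, we integrate first in $y_i$. Slices which are empty or of full measure contribute zero, so the entry vanishes for $i>k$. If $\mu_i>0$, the other slices have the form $\{|y_i|>s\}$ with $s>0$, and the integral of $\phi''$ over them is $-2\phi'(s)>0$. If $\mu_i<0$, they have the form $\{|y_i|<s\}$, and the integral is $2\phi'(s)<0$. In both cases such slices occur with positive measure, because $A$ is indefinite.

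Hence $S^TZS=\diag(t_1\mu_1,\dots,t_k\mu_k,0,\dots,0)$, with all $t_i>0$. If $W$ consists of the first $k$ columns of $S^{-T}$, then
\[
A+sZ=W\diag\big((1+st_i)\mu_i\big)W^T.
\]
For small $s$, the product of the nonzero eigenvalues of this matrix equals $\det(W^TW)\prod_i(1+st_i)\mu_i$. Thus $\psi_k(A+sZ)^k=\psi_k(A)^k\prod_i(1+st_i)$, and we differentiate at $s=0$.
\end{proof}

Given weights $\omega_1=1$ and $\omega_2,\dots,\omega_d>0$, set
\[
\Psi(A):=\max_{1\leq k\leq d}\omega_k\psi_k(A).
\]
Then $|A|\leq\Psi(A)\leq C|A|$. An index attaining the maximum is called \emph{active} at $A$.

\begin{Lemma}[A Lyapunov function]\label{l_lyap}
There are weights, depending only on $d,\lambda,\Lambda$, such that the following holds. If $(a,A)\in\mathcal K$ and $k$ is active at $A$, then $k\geq2$ and $D\psi_k(A):Z(a,A)>0$.
\end{Lemma}

\begin{proof}
Take $\omega_2$ so large that $\omega_2\psi_2>1$ on $\mathcal N$. Suppose $\omega_k$ has been chosen, with $2\leq k<d$. On the compact subset of $\mathcal K$ where $\omega_k\psi_k\geq1$, the function $D\psi_k:Z$ is continuous. By Lemma \ref{l_sign}, it is positive at the points of this set where $\psi_{k+1}=0$. Hence it is positive at those where $\psi_{k+1}\leq\delta_k$, for some $\delta_k>0$. Set $\omega_{k+1}:=\omega_k/\delta_k$.

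If $k$ is active at $A\in\mathcal N$, then $k\geq2$ and $\omega_k\psi_k(A)\geq1$. For $k=d$ we apply Lemma \ref{l_sign}. For $k<d$ we have $\psi_{k+1}(A)\leq\omega_k\psi_k(A)/\omega_{k+1}\leq\delta_k$, and the choice of $\delta_k$ applies.
\end{proof}

We fix these weights and turn to the limiting problem.

\begin{Proposition}[Global solutions with a conical interface]\label{p_global}
Let $A\in\mathcal N$, let $G$ satisfy A\ref{a_ell}, and let $c_+>c_-$ be constants. Suppose $v\in W^{2,2d}_{\rm loc}(\R^d)$ satisfies $v(0)=0$, $Dv(0)=0$ and
\begin{equation}\label{eq_global}
G(D^2v)=c_\pm\ \mbox{ in }\{\pm P_A>0\},\qquad\sup_{\rho>0}\|D^2v-E(\rho)\|_{2d,\rho}<\infty,
\end{equation}
where $E(\rho):=(D^2v)_\rho$. If $d\geq3$, suppose also that $G$ is convex and satisfies \eqref{eq_split} for some $\lambda I\leq a\leq\Lambda I$. Then there is $\rho\in(0,1/2]$ such that
\[
D\psi_k(A):E(\rho)<0\quad\mbox{for every $k$ active at $A$.}
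\]
\end{Proposition}

\begin{proof}
The first step settles the case $d\geq3$, and the others deal with the plane.

\step{1}By \eqref{eq_global}, $v=O(|x|^2\log|x|)$ at infinity. The polynomial $P_A$ is invariant under translations in $\ker A$. Hence there is $v_0\in W^{2,2d}_{\rm loc}(\R^d)$, with the same invariance and the same growth bound, such that $a:D^2v_0=c_\pm$ in $\{\pm P_A>0\}$. Indeed, on $(\ker A)^\perp$ one takes a Newtonian potential, subtracting from the kernel its second order Taylor polynomial at $x=0$ when the pole lies outside the unit ball.

Since $\Pi D^2v_0\Pi=0$, property \eqref{eq_split} gives $G(D^2(v-v_0))=0$ in $\R^d$. By Proposition \ref{p_EK},
\[
[D^2(v-v_0)]_{C^\alpha(B_R)}\leq CR^{-\alpha}\log R\longrightarrow0\quad\mbox{as }R\to\infty.
\]
So $\Pi D^2v\Pi$ is constant. Using \eqref{eq_split} again, $a:D^2v$ differs from $(c_+-c_-)\chi_{\{P_A>0\}}$ by a constant. Integration by parts yields
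\[
\frac{d}{dt}\int\Gamma^a_t\,D^2v\,dx=\int(a:D^2v)\,D^2\Gamma^a_t\,dx=\frac{c_+-c_-}{t}\,Z(a,A).
\]
Summing the bound in \eqref{eq_global} over dyadic annuli, we see that $\int\Gamma^a_{\rho^2}D^2v\,dx-E(\rho)$ is bounded. Therefore
\[
E(\rho)=2(c_+-c_-)Z(a,A)\log\rho+O(1),
\]
and Lemma \ref{l_lyap} gives the conclusion for small $\rho$.

\step{2}Let $d=2$. The only active index is $2$, and $\psi_2=\sqrt{-\det}$ near $A$. We make a linear change of variables which turns $P_A$ into $x_1x_2$. It preserves \eqref{eq_global}, with other ellipticity constants, since averages of $D^2v$ over comparable discs and ellipses differ by a bounded amount. In the new variables, $D\psi_2(A):E$ is a positive multiple of $E_{12}$. It thus suffices to prove that $E_{12}(\rho)$ is not bounded below as $\rho\to0$. Suppose it is.

Write $X=v_{11}$, $q=v_{12}$ and $Y=v_{22}$. In $\{x_2\neq0\}$ the right-hand side is locally independent of $x_2$, so Proposition \ref{p_KS}(iii) applies to $v_2$. There, $q$ and $Y$ are continuous and belong to $H^1_{\rm loc}$, and
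\begin{equation}\label{eq_orient}
dY\wedge dq=-\det D^2v_2\;dx_1\wedge dx_2\geq0.
\end{equation}
Likewise, $X$ and $q$ are continuous and belong to $H^1_{\rm loc}$ in $\{x_1\neq0\}$.

Each disc $B_{|x|/2}(x)$ misses one of the axes, so in it $q$ solves a uniformly elliptic equation in divergence form. The local boundedness estimate and \eqref{eq_global} give $|q(x)-E_{12}(2|x|)|\leq C$. Consequently,
\[
\ell:=\liminf_{x\to0}q(x)>-\infty.
\]

\step{3}Suppose $\ell$ is finite, and let $\varepsilon>0$. Harnack's inequality for $q-\ell+\varepsilon$ shows that $q\leq\ell+C\varepsilon$ on a sequence of circles shrinking to the origin. By the strong maximum principle, the same holds between them. Hence $q(x)\to\ell$ as $x\to0$.

Along a sequence $\rho\to0$, the functions $\rho^{-2}v(\rho\,\cdot)-P_{E(\rho)}$ converge locally uniformly to some $\tilde v$. The numbers $G(E(\rho))$ are bounded, so we may also assume that $G(E(\rho)+\cdot)$ converges to a uniformly elliptic operator $\tilde G$. Then $\tilde G(D^2\tilde v)=c_\pm$ classically in $\{\pm x_1x_2>0\}$. Moreover $\tilde v_{12}=0$ in $\R^2$, so $\tilde v=h_1(x_1)+h_2(x_2)$.

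The equations at $(\pm1,1)$ give $h_1''(1)>h_1''(-1)$. Those at $(\pm1,-1)$ give the opposite inequality. This is impossible, and so $\ell=+\infty$.

\step{4}Solving the equation for $Y$, we write it as $Y=y_\pm(X,q)$ in $\{\pm x_1x_2>0\}$. The functions $y_\pm$ are Lipschitz and decrease in $X$ with slope bounded away from zero. Also, $y_+-y_-\geq c>0$. Thus
\[
T\big(y_+(X,q),q\big):=\big(y_-(X,q),q\big)
\]
defines a bi-Lipschitz homeomorphism of $\R^2$. On each horizontal line it is increasing and moves every point to the left by at least $c$.

There is a locally Lipschitz function $\Theta(y,q)$, increasing in $y$, such that
\[
\Theta\circ T^2=\Theta-1.
\]
To construct it, interpolate linearly between $-1$ and $0$ on the segment from $T^2(0,q)$ to $(0,q)$, and extend by the displayed identity. Set
\[
\Phi:=\Theta(Y,q)\ \mbox{ in }\{x_2>0\},\qquad\Phi:=\Theta(T(Y,q))\ \mbox{ in }\{x_2<0\}.
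\]
In the second and third quadrants, $\Phi=\Theta(y_-(X,q),q)$. In the first quadrant, $\Phi=\Theta(y_+(X,q),q)$. In the fourth, $\Phi=\Theta(y_+(X,q),q)-1$. Hence, if $\theta\in(0,2\pi)$ is the polar angle,
\[
\Xi:=\Phi+\frac{\theta}{2\pi}\in H^1_{\rm loc}(\R^2\setminus\{0\}).
\]

Take $t>\max_{\partial B_1}q$ and let $\zeta:=\min\{(q-t)^+,1\}$ in $B_1$. This function vanishes near $\partial B_1$ and equals $1$ near the origin, because $\ell=+\infty$. So $d\zeta$ has compact support in the punctured disc, and $\int_{B_1}d\Xi\wedge d\zeta=0$. With $d\Phi$ computed away from the axes, it follows that
\[
\int_{B_1}d\Phi\wedge d\zeta=-\frac1{2\pi}\int_{B_1}d\theta\wedge d\zeta=\frac1{2\pi}\int_0^{2\pi}\!\!\int_0^1\partial_r\zeta\,dr\,d\theta=-1.
\]

On the other hand, in each half-plane $\{\pm x_2>0\}$, $\Phi$ is a locally Lipschitz function of $(Y,q)$ which increases in $Y$. Mollifying this function, using \eqref{eq_orient} and passing to the weak limit in $H^1_{\rm loc}$, we get $d\Phi\wedge dq\geq0$. Thus $d\Phi\wedge d\zeta\geq0$ almost everywhere, a contradiction.
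\end{proof}

\begin{Proposition}[Decrease of the Lyapunov function]\label{p_step}
There is $\eta\in(0,1/8)$, depending only on the data, such that the following holds. If
\[
r\leq\eta,\qquad|A(r)|\geq1/\eta,\qquad|Du(0)|\leq\eta r|A(r)|,
\]
then $\Psi(A(s))\leq\Psi(A(r))$ for some $s\in[\eta r,r/2]$.
\end{Proposition}

\begin{proof}
Suppose the statement fails for $\eta=1/n$, with a solution $u_n$, sources $f_{\pm,n}$ and a radius $r_n$. Put $M_n:=A_n(r_n)$, $R_n:=|M_n|$ and
\[
v_n(x):=\frac{u_n(r_nx)-r_nDu_n(0)\cdot x}{r_n^2}-P_{M_n}(x).
\]
By Proposition \ref{p_bmo}, along a subsequence, $M_n/R_n\to A\in\mathcal N$ and $v_n\to v$ weakly in $W^{2,2d}_{\rm loc}(\R^d)$ and strongly in $C^1_{\rm loc}(\R^d)$. We may also assume that
\[
F(M_n+\cdot)-F(M_n)\to G,\qquad f_{\pm,n}(0)-F(M_n)\to c_\pm,
\]
where $c_+-c_-\geq\kappa$.

Now $u_n(r_n\,\cdot)/(r_n^2R_n)\to P_A$ locally uniformly. So, on compact subsets of $\{P_A\neq0\}$, the function $u_n(r_n\,\cdot)$ has the sign of $P_A$ for large $n$. By stability and Proposition \ref{p_EK}, $v$ solves the equation in \eqref{eq_global}. The bound in \eqref{eq_global} is inherited from \eqref{eq_bmo}. In view of Lemma \ref{l_tangent}, Proposition \ref{p_global} applies and provides a radius $\rho$.

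We have $A_n(\rho r_n)=M_n+E_n$, with $E_n\to E(\rho)$. Along a further subsequence, a fixed index $k$ is active at $M_n+E_n$; by continuity, it is active at $A$. Since $D\psi_k$ is homogeneous of degree zero and continuous near $A$,
\[
\Psi(M_n+E_n)-\Psi(M_n)\leq\omega_k\big(\psi_k(M_n+E_n)-\psi_k(M_n)\big)\to\omega_kD\psi_k(A):E(\rho)<0.
\]
For large $n$, the radius $s=\rho r_n$ contradicts our assumption.
\end{proof}

\begin{Corollary}\label{c_cone}
There is $r_*\in[0,1/8]$ such that $|Du(0)|\geq r_*$ and $|A(r)|\leq C$ for all positive $r\in[r_*,1/8]$. The constant $C$ depends only on the data.
\end{Corollary}

\begin{proof}
Start from $r_0=\eta$. If $|A(r_j)|<1/\eta$, set $r_{j+1}=r_j/2$. If Proposition \ref{p_step} applies at $r_j$, let $r_{j+1}$ be the radius it provides. In the remaining case $|Du(0)|>r_j$; we then stop and set $r_*=r_j$. If the process never stops, set $r_*=0$.

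By \eqref{eq_log}, $\Psi(A(r_{j+1}))\leq\max\{\Psi(A(r_j)),C\}$, so the matrices $A(r_j)$ are bounded. Since $\eta\leq r_{j+1}/r_j\leq1/2$, estimate \eqref{eq_log} also covers the intermediate radii.
\end{proof}

\section{Scales with a flat interface}\label{sec_flat}

Below the radius $r_*$ we compare $u$ with solutions of a problem whose interface is a hyperplane.

\begin{Definition}[Flat solutions]
Fix a unit vector $\nu$ and constants $|g_\pm|\leq C_0$. A \emph{flat solution} is a function $v\in W^{2,d}_{\rm loc}$ such that $F(D^2v)=g_\pm$ in $\{\pm x\cdot\nu>0\}$. A \emph{broken quadratic} is a flat solution of the form
\[
Q(x)=l(x)+P_M(x)+\frac t2\big((x\cdot\nu)^+\big)^2,
\]
with $l$ affine. We call $M$ the matrix of $Q$.
\end{Definition}

Thus $F(M)=g_-$ and $F(M+t\nu\otimes\nu)=g_+$, which forces $|t|\leq2C_0/\lambda$. For a flat solution in $B_r$ and a unit vector $\tau\perp\nu$, set
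\[
\mu_\tau(v,r):=\essinf_{B_{r/2}}v_{\tau\tau},\qquad J_\tau(v,r):=\essinf_{B_{r/4}}v_{\tau\tau}-\mu_\tau(v,r)\geq0.
\]
The next lemma is the part of the Evans--Krylov argument which survives the jump.

\begin{Lemma}[Tangential second derivatives]\label{l_tan}
Let $F$ be convex, let $v$ be a flat solution in $B_r$, and let $\tau\perp\nu$ be a unit vector. For every $c\in\R$,
\begin{gather}
\mu_\tau(v,r)\geq c-C\|(v_{\tau\tau}-c)^-\|_{p_0,3r/4},\label{eq_lmp}\\
\|v_{\tau\tau}-\mu_\tau(v,r)\|_{p_0,r/4}\leq CJ_\tau(v,r),\label{eq_wh}
\end{gather}
where $C=C(d,\lambda,\Lambda)$.
\end{Lemma}

\begin{proof}
Let $z_h:=h^{-2}\left(v(\cdot+h\tau)+v(\cdot-h\tau)-2v\right)$. By convexity,
\[
F\Big(D^2v+\frac{h^2}2D^2z_h\Big)\leq F(D^2v)
\]
almost everywhere, so $\PP^-(D^2z_h)\leq0$. Along a sequence $h\to0$, we have $z_h\to v_{\tau\tau}$ in $L^d_{\rm loc}$ and almost everywhere. Proposition \ref{p_KS}(ii), applied to $z_h-c$, gives \eqref{eq_lmp}; in particular, $\mu_\tau(v,r)$ is finite.

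Since $z_h$ is an average of translates of $v_{\tau\tau}$, we have $z_h\geq\mu_\tau(v,r)$ in $B_{3r/8}$ for small $h$. The weak Harnack inequality for $z_h-\mu_\tau(v,r)$ gives \eqref{eq_wh} in the limit.
\end{proof}

\begin{Proposition}[Approximation by broken quadratics]\label{p_flat}
There is $\rho\in(0,1/8)$, depending only on $d,\lambda,\Lambda$, with the following property. Let $v$ be a flat solution in $B_1$, let $Q$ be a broken quadratic with the same $\nu,g_\pm$ and with matrix $M$, and suppose $\|v-Q\|_{L^\infty(B_1)}\leq\varepsilon$, where $\varepsilon>0$. Then
\begin{equation}\label{eq_improve}
\|v-\tilde Q\|_{L^\infty(B_\rho)}\leq\tfrac12\varepsilon\rho^2
\end{equation}
for some broken quadratic $\tilde Q$, in each of the following cases.
\begin{enumerate}
\item[(i)] $d=2$.
\item[(ii)] $d\geq3$, and there are $R\geq1/\delta$ and unit vectors $\tau_1,\dots,\tau_L\perp\nu$ such that
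\[
\Big|\frac MR-\bar A\Big|\leq\delta,\quad\varepsilon\leq\delta R,\quad|\tau_i-\bar\tau_i|\leq\delta,\quad\sum_{i=1}^LJ_{\tau_i}(v,1)\leq\delta\varepsilon.
\]
Here $\bar A\neq0$ is a fixed matrix with $F^*(\bar A)=0$, and $\bar\tau_1,\dots,\bar\tau_L$ are fixed unit vectors in $\ker\bar A$ whose tensor squares span the symmetric matrices on $\ker\bar A$; the case $L=0$ is allowed. The number $\delta>0$ depends only on these objects and on the data.
\end{enumerate}
\end{Proposition}

\begin{proof}
The function $w:=(v-Q)/\varepsilon$ satisfies $|w|\leq1$, and \eqref{eq_pucci} with $g=0$ in the whole ball.

\step{1}Let $d=2$ and $\tau\perp\nu$. By Proposition \ref{p_KS}(iii), $|Dw|\leq C$ in $B_{3/4}$. The difference quotients of $w$ in the direction $\tau$ also satisfy \eqref{eq_pucci} with $g=0$, so $\|Dw_\tau\|_{C^\alpha(B_{1/2})}\leq C$. On each side of the interface, the equation expresses $v_{\nu\nu}$ as a Lipschitz function of $Dv_\tau$.

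Hence $D^2v$ has one-sided limits at the origin. They solve the respective equations and differ by a multiple of $\nu\otimes\nu$. Together with $v(0)$ and $Dv(0)$, they define a broken quadratic $\tilde Q$ with $|v-\tilde Q|\leq C\varepsilon|x|^{2+\alpha}$ in $B_{1/2}$. This proves (i).

\step{2}Suppose (ii) fails along a sequence with $\delta_n\to0$, for a radius $\rho$ to be fixed below. Passing to a subsequence, $\nu_n\to\nu$ and $w_n\to w$ locally uniformly in $B_1$. The limit satisfies
\begin{equation}\label{eq_across}
\PP^-(D^2w)\leq0\leq\PP^+(D^2w)\quad\mbox{in }B_1
\end{equation}
in the viscosity sense.

On the two sides of the interface we have $G_n^\pm(D^2w_n)=0$, where $G_n^\pm$ are the operators of Lemma \ref{l_tangent} built from the two Hessians of $Q_n$. We may assume $G_n^\pm\to G^\pm$. Both limits satisfy \eqref{eq_split} with the same $a\in\partial F^*(\bar A)$ and the projection $\Pi$ onto $\ker\bar A$. By Proposition \ref{p_EK}, $w_n\to w$ in $C^2_{\rm loc}(B_1\setminus\nu^\perp)$.

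Tangential second derivatives of $Q_n$ are constant. Hence \eqref{eq_wh} and the hypothesis on $J$ show that each $w_{\bar\tau_i\bar\tau_i}$ is constant in $B_{1/4}\setminus\nu^\perp$. The same is then true of $\Pi D^2w\Pi$, and \eqref{eq_split} yields constants $c_\pm$ with
\[
a:D^2w=c_\pm\quad\mbox{in }B_{1/4}\cap\{\pm x\cdot\nu>0\}.
\]
The interior estimate at the points $\pm\nu/8$ gives $|c_\pm|\leq C(d,\lambda,\Lambda)$.

\step{3}Set
\[
t:=\frac{c_+-c_-}{\nu\cdot a\nu},\qquad h:=w-\frac t2\big((x\cdot\nu)^+\big)^2.
\]
Then $a:D^2h=c_-$ in $B_{1/4}\setminus\nu^\perp$. We use \eqref{eq_across} to extend this equation across the interface.

Let $\tilde h$ solve it in $B_{1/4}$ with the boundary values of $h$, and let $s>0$. By the maximum principle in each half-ball, $h-\tilde h+s|x\cdot\nu|$ attains its maximum on $\partial B_{1/4}$ or at a point $y\in B_{1/4}\cap\nu^\perp$. In the second case, for every $K>0$, a vertical translate of $\tilde h-K(x\cdot\nu)^2$ touches $w$ locally from above at $y$. For large $K$ this contradicts \eqref{eq_across}. Therefore $h\leq\tilde h+s/4$. Letting $s\to0$, and arguing in the same way from below, we get $h=\tilde h$.

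\step{4}Let $l+P_N$ be the second order Taylor polynomial of $h$ at the origin. Then $|h-l-P_N|\leq C\rho^3$ in $B_\rho$, with $C=C(d,\lambda,\Lambda)$. Fix $\rho$ so that $C\rho\leq1/4$.

Approaching the origin from both sides, we find $G^-(N)=G^+(N+t\nu\otimes\nu)=0$. By ellipticity, there are $N_n\to N$ and $t_n\to t$ with
\[
G_n^-(N_n)=G_n^+(N_n+t_n\nu_n\otimes\nu_n)=0.
\]
Consequently,
\[
\tilde Q_n:=Q_n+\varepsilon_n\Big(l+P_{N_n}+\frac{t_n}2\big((x\cdot\nu_n)^+\big)^2\Big)
\]
is a broken quadratic. It satisfies \eqref{eq_improve} for large $n$, a contradiction.
\end{proof}

\begin{Proposition}[Hessian control at all scales]\label{p_all}
There is $C$, depending only on the data, such that $|A(r)|\leq C$ for $0<r\leq1/8$.
\end{Proposition}

\begin{proof}
By Corollary \ref{c_cone}, we may assume $r_*>0$. Replace $u$ by $r_*^{-2}u(r_*\,\cdot)$. Now \eqref{eq_bmo}--\eqref{eq_log} hold for $r\leq1$, and
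\[
u(0)=0,\qquad|Du(0)|\geq1,\qquad|A(1)|\leq C.
\]
We have to bound $A(r)$ for $r\leq1$. Take $\nu:=Du(0)/|Du(0)|$ and $g_\pm:=f_\pm(0)$, and let $g$ be equal to $g_\pm$ on $\{\pm x\cdot\nu>0\}$.

\step{1}By \eqref{eq_taylor} and \eqref{eq_log}, $|u-Du(0)\cdot x|\leq Cr^{3/2}$ in $B_r$. So, in $B_r$, the function $u$ has the sign of $x\cdot\nu$ outside a slab of width $Cr^{3/2}$. It follows that
\[
\|F(D^2u)-g\|_{d,r}\leq Cr^\sigma,\qquad\sigma:=\min\{\gamma,1/(2d)\}.
\]
Let $v^r$ be the flat solution in $B_r$ with the boundary values of $u$. By Proposition \ref{p_KS}(i),
\begin{equation}\label{eq_replace}
r^{-2}\|u-v^r\|_{L^\infty(B_r)}+\|D^2u-D^2v^r\|_{p_0,3r/4}\leq Cr^\sigma.
\end{equation}

Let $\varepsilon(r)$ be the minimum of $r^{-2}\|u-Q\|_{L^\infty(B_r)}$ over broken quadratics, and let $M(r)$ be the matrix of a minimizer. Since $F(A(r))$ is bounded, adding a bounded multiple of the identity to $A(r)$ produces the matrix of a broken quadratic. Hence \eqref{eq_taylor} gives $\varepsilon(r)\leq C$. Comparing polynomials on half-balls, with $\rho$ from Proposition \ref{p_flat}, we also get
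\begin{equation}\label{eq_move}
|M(r)-A(r)|\leq C,\qquad|M(\rho r)-M(r)|\leq C\big(\varepsilon(r)+\varepsilon(\rho r)\big).
\end{equation}

If $d=2$, Proposition \ref{p_flat}(i) and \eqref{eq_replace} give $\varepsilon(\rho r)\leq\frac12\varepsilon(r)+Cr^\sigma$. Then $\sum_j\varepsilon(\rho^j)\leq C$, and the result follows from \eqref{eq_move} and \eqref{eq_log}. From now on, $d\geq3$.

\step{2}Let $\tau\perp\nu$ be a unit vector, and abbreviate $\mu_\tau(r):=\mu_\tau(v^r,r)$ and $J_\tau(r):=J_\tau(v^r,r)$. By \eqref{eq_bmo} and \eqref{eq_replace}, $\|D^2v^r-A(r)\|_{p_0,3r/4}\leq C$. This bounds $\mu_\tau(r)-\tau\cdot A(r)\tau$ from above, and \eqref{eq_lmp} bounds it from below. Thus
\[
|\mu_\tau(r)-\tau\cdot A(r)\tau|\leq C.
\]

In $B_{\rho r}\subset B_{r/4}$ we have $v^r_{\tau\tau}\geq c:=\mu_\tau(r)+J_\tau(r)$. Hence $(v^{\rho r}_{\tau\tau}-c)^-\leq|D^2v^{\rho r}-D^2v^r|$ there. Applying \eqref{eq_lmp} to $v^{\rho r}$, and using \eqref{eq_replace} at both radii, we obtain
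\[
\mu_\tau(\rho r)\geq\mu_\tau(r)+J_\tau(r)-Cr^\sigma.
\]
Summation gives, for all $r\leq1$ and $k\geq0$,
\begin{equation}\label{eq_sum}
0\leq\sum_{j=0}^{k-1}J_\tau(\rho^jr)\leq\tau\cdot\big(A(\rho^kr)-A(r)\big)\tau+C.
\end{equation}
Taking $r=1$ and recalling \eqref{eq_log}, we get in particular
\begin{equation}\label{eq_semi}
\tau\cdot A(s)\tau\geq-C\quad\mbox{for all }s\leq1.
\end{equation}

\step{3}Suppose the proposition is false. Then there are solutions $u_n$, normalized as above, with $\sup_{r\leq1}|A_n(r)|>n$. For large $n$, let $s_n$ be the largest radius with $|A_n(s_n)|=n$. Along a subsequence, $\nu_n\to\nu$ and the curves
\[
\left\{A_n(r)/n:\ s_n\leq r\leq1\right\}
\]
converge in the Hausdorff distance to a compact set $\mathcal C$, which contains a matrix of norm one. By \eqref{eq_bmo} and \eqref{eq_semi}, every $A\in\mathcal C$ satisfies $F^*(A)=0$ and is nonnegative on $\nu^\perp$.

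Choose $\bar A\in\mathcal C$ of \emph{maximal rank}; then $\bar A\neq0$. We claim that $\ker\bar A\subset\nu^\perp$. Otherwise $\bar A$ would be nonnegative on $\nu^\perp+\ker\bar A=\R^d$, and $F^*(\bar A)$ would be positive.

Choose $\bar\tau_1,\dots,\bar\tau_L$ and $\delta$ as in Proposition \ref{p_flat}(ii). By the claim, there are unit vectors $\tau_{i,n}\perp\nu_n$ with $\tau_{i,n}\to\bar\tau_i$. In the rest of the proof, $\beta<\frac12\min\{\delta,|\bar A|\}$ is a small positive number. Constants may depend on $\bar A$ and $\delta$, but not on $\beta$ or $n$.

Write $A\in\mathcal C$ in blocks with respect to $(\ker\bar A)^\perp\oplus\ker\bar A$. If $|A-\bar A|\leq2\beta$ and $\beta$ is small, the block $A_{11}$ has a bounded inverse. Since the rank of $A$ does not exceed that of $\bar A$, the Schur complement vanishes. Hence
\begin{equation}\label{eq_schur}
|A_{22}|=|A_{21}A_{11}^{-1}A_{12}|\leq C\beta^2.
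\end{equation}

\step{4}Pick $r_n'\in[s_n,1]$ with $A_n(r_n')/n\to\bar A$. Since $A_n(1)/n\to0$, for large $n$ there is a first radius $r_n''\in(r_n',1)$ at which $|A_n/n-\bar A|=\beta$. For $r\in[r_n',r_n'']$, estimates \eqref{eq_move} and \eqref{eq_schur} give
\begin{equation}\label{eq_window}
\Big|\frac{M_n(r)}n-\bar A\Big|\leq\delta,\qquad|\tau_{i,n}\cdot A_n(r)\tau_{i,n}|\leq\big(C\beta^2+o(1)\big)n,
\end{equation}
uniformly in $r$. We claim that, for these radii and large $n$,
\begin{equation}\label{eq_rec}
\varepsilon_n(\rho r)\leq\frac12\varepsilon_n(r)+C\sum_{i=1}^LJ_{\tau_{i,n}}(r)+Cr^\sigma.
\end{equation}
Indeed, by \eqref{eq_replace}, the rescaling of $v_n^r$ to $B_1$ is within $\varepsilon:=\varepsilon_n(r)+Cr^\sigma\leq\delta n$ of a broken quadratic with matrix $M_n(r)$. If $\sum_iJ_{\tau_{i,n}}(r)\leq\delta\varepsilon$, we use Proposition \ref{p_flat}(ii) with $R=n$. If not, then
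\[
\varepsilon_n(\rho r)\leq\rho^{-2}\varepsilon\leq\rho^{-2}\delta^{-1}\sum_iJ_{\tau_{i,n}}(r).
\]

We sum \eqref{eq_rec} over the radii $\rho^jr_n''$ which lie in $[r_n',r_n'']$, omitting the last one. By \eqref{eq_sum} and \eqref{eq_window}, the sum of $\varepsilon_n$ over all these radii is at most $C+(C\beta^2+o(1))n$. Then \eqref{eq_move} and \eqref{eq_log} give
\[
(\beta-o(1))n\leq|A_n(r_n'')-A_n(r_n')|\leq C+\big(C\beta^2+o(1)\big)n.
\]
Dividing by $n$ and letting $n\to\infty$, we obtain $\beta\leq C\beta^2$. This is false for small $\beta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo_main}]
We have $D^2u=0$ almost everywhere on $\{u=0\}$. Let $x_0\in B_{1/2}$ with $u(x_0)\neq0$, and let $s$ be the distance from $x_0$ to $\{u=0\}$. If $s\geq1/16$, Proposition \ref{p_EK} in $B_{1/16}(x_0)$ bounds $D^2u(x_0)$.

Otherwise, take a zero $y\in B_{3/4}$ with $|y-x_0|=s$. Proposition \ref{p_all} and \eqref{eq_taylor}, both centered at $y$, give
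\[
|u(x)-Du(y)\cdot(x-y)|\leq Cs^2\quad\mbox{in }B_{2s}(y)\supset B_s(x_0).
\]
The ball $B_s(x_0)$ lies in a single phase. The $C^{2,\alpha}$-estimate of Proposition \ref{p_EK}, rescaled to this ball, yields $|D^2u(x_0)|\leq C$. By scaling and covering, $u\in C^{1,1}_{\rm loc}(B_1)$.
\end{proof}

\section{The vectorial problem}\label{sec_system}

For \eqref{eq_system} the operator is linear, and the Euclidean norm serves as a Lyapunov function. We use the projection onto harmonic polynomials and its derivative formula, as in the scalar work \cite{IMN}. The right-hand side is not uniformly H\"older continuous off the zero set, so we argue at every point. The key observation is that the constant and linear parts of $\mathbf u$ each produce no drift, and compete only in a logarithmically bounded range of scales.

Let $\mathbf n(z):=z/|z|$ for $z\in\R^m\setminus\{0\}$, and $\mathbf n(0):=0$. We need the elementary inequalities
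\begin{equation}\label{eq_elem}
z\cdot\mathbf n(z+z')\geq|z|-2|z'|,\qquad|\mathbf n(z+z')-\mathbf n(z)|\leq2\Big(\frac{|z'|}{|z|}\Big)^{1/2}.
\end{equation}
The second one holds for $z\neq0$, because its left-hand side is at most $2\min\{1,|z'|/|z|\}$.

\begin{proof}[Proof of Theorem \ref{teo_system}]
Multiplying $\mathbf u$ and $f$ by the same constant, we assume $\|\mathbf u\|_{L^\infty}+\|f\|_{C^\gamma}\leq1$. Move the origin to a Lebesgue point of $D^2\mathbf u$ in $B_{1/2}$. Each component satisfies \eqref{eq_ineq} with $F=\tr$, so Proposition \ref{p_bmo} applies.

\step{1}Let $\mathcal H$ be the space of $\R^m$-valued homogeneous harmonic polynomials of degree two, with the inner product of $L^2(\partial B_1)$. For $r\leq1/8$, let $H_r$ be the orthogonal projection of $\mathbf u_r:=r^{-2}\mathbf u(r\,\cdot)$ onto $\mathcal H$, and let $N(r):=\|H_r\|$. Write $b:=\mathbf u(0)$ and $W:=D\mathbf u(0)$.

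Affine maps are orthogonal to $\mathcal H$, and $\Delta\mathbf u$ is bounded. Hence \eqref{eq_taylor} gives $|D^2H_r-(D^2\mathbf u)_r|\leq C$ and
\begin{equation}\label{eq_dec}
\mathbf u_r(x)=\frac b{r^2}+\frac{Wx}r+H_r(x)+\mathbf e_r(x),\qquad|\mathbf e_r|\leq C\ \mbox{ in }B_1.
\end{equation}
In particular $N(1/8)\leq C$, and it suffices to bound $N$.

We have $r\partial_r\mathbf u_r=x\cdot D\mathbf u_r-2\mathbf u_r$. For $H\in\mathcal H$, Green's formula therefore gives
\begin{equation}\label{eq_ode}
r\frac d{dr}\langle H_r,H\rangle=\int_{B_1}H\cdot\Delta\mathbf u_r\,dx=f(0)\int_{B_1}H\cdot\mathbf n(\mathbf u_r)\,dx+O\big(r^\gamma\|H\|\big).
\end{equation}

\step{2}Let $\|W\|$ be the operator norm of $W$, and put
\[
\ell(r):=\frac{|b|}{r^2}+\frac{\|W\|}r.
\]
By \eqref{eq_elem}, \eqref{eq_dec} and the equivalence of norms on $\mathcal H$,
\[
\int_{B_1}H_r\cdot\mathbf n(\mathbf u_r)\,dx\geq cN(r)-C(1+\ell(r)).
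\]
Since $f(0)\geq0$, there is $K=K(d,m)$ such that $N'(r)\geq-Cr^{\gamma-1}$ whenever $N(r)>K(1+\ell(r))$. Given such an $r$, integrate up to the first larger radius at which this condition fails, or up to $1/8$. As $\ell$ is nonincreasing, we obtain
\[
N(r)\leq C(1+\ell(r))\quad\mbox{for all }r\leq1/8.
\]

If $\ell\equiv0$, we are done. Otherwise, let $r_1$ be the largest radius in $(0,1/8]$ with $\ell(r_1)\geq1$. Then $N\leq C$ on $[r_1,1/8]$. For $r\leq r_1$ we have $\ell(r)\geq r_1/r$, while \eqref{eq_ode} gives $N(r)\leq C(1+\log(r_1/r))$. Consequently,
\begin{equation}\label{eq_small}
\sup_{B_1}|H_r+\mathbf e_r|\leq C(r/r_1)^{1/2}\ell(r)\quad\mbox{for }r\leq r_1.
\end{equation}

\step{3}Let $r_2:=|b|/\|W\|\in[0,\infty]$ and, for $r\leq r_1$,
\[
\omega(r):=\min\Big\{\frac r{r_2},\frac{r_2}r\Big\}+\Big(\frac r{r_1}\Big)^{1/2}.
\]

If $r\leq r_2$, then $\ell(r)\leq2|b|/r^2$. From \eqref{eq_elem}, \eqref{eq_dec} and \eqref{eq_small},
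\[
|\mathbf n(\mathbf u_r)-\mathbf n(b)|\leq C\omega(r)^{1/2}\quad\mbox{in }B_1.
\]
If $r>r_2$, then $\ell(r)\leq2\|W\|/r$. There is a unit vector $e$ with $|Wx|\geq\|W\||x\cdot e|$ for all $x$, and the same estimates give
\[
|\mathbf n(\mathbf u_r(x))-\mathbf n(Wx)|\leq C\omega(r)^{1/2}|x\cdot e|^{-1/2}\quad\mbox{in }B_1.
\]
The last factor is integrable.

Every $H\in\mathcal H$ is even and has mean zero in $B_1$. It is therefore orthogonal in $L^2(B_1)$ both to the constant $\mathbf n(b)$ and to the odd map $\mathbf n(Wx)$. In either case, \eqref{eq_ode} yields $r\|\partial_rH_r\|\leq C(\omega(r)^{1/2}+r^\gamma)$. Hence, for $r\leq r_1$,
\[
N(r)\leq N(r_1)+C\int_0^{r_1}\left(\omega(s)^{1/2}+s^\gamma\right)\frac{ds}s\leq C,
\]
with $C$ independent of $r_1$ and $r_2$. Letting $r\to0$ gives $|D^2\mathbf u(0)|\leq C$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACF} H.~W. Alt, L.~A. Caffarelli, and A.~Friedman. Variational problems with two phases and their free boundaries. {\em Trans. Amer. Math. Soc.}, 282:431--461, 1984.

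\bibitem{ALS} J.~Andersson, E.~Lindgren, and H.~Shahgholian. Optimal regularity for the no-sign obstacle problem. {\em Comm. Pure Appl. Math.}, 66:245--262, 2013.

\bibitem{ASUW} J.~Andersson, H.~Shahgholian, N.~N. Uraltseva, and G.~S. Weiss. Equilibrium points of a singular cooperative system with free boundary. {\em Adv. Math.}, 280:743--771, 2015.

\bibitem{ASW} J.~Andersson, H.~Shahgholian, and G.~S. Weiss. On the singularities of a free boundary through Fourier expansion. {\em Invent. Math.}, 187:535--587, 2012.

\bibitem{AW} J.~Andersson and G.~S. Weiss. Cross-shaped and degenerate singularities in an unstable elliptic free boundary problem. {\em J. Differential Equations}, 228:633--640, 2006.

\bibitem{CC} L.~A. Caffarelli and X.~Cabr\'e. {\em Fully nonlinear elliptic equations}. American Mathematical Society, Providence, RI, 1995.

\bibitem{CCKS} L.~A. Caffarelli, M.~G. Crandall, M.~Kocan, and A.~\'Swi\k{e}ch. On viscosity solutions of fully nonlinear equations with measurable ingredients. {\em Comm. Pure Appl. Math.}, 49:365--397, 1996.

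\bibitem{CDS} L.~A. Caffarelli, D.~De~Silva, and O.~Savin. Two-phase anisotropic free boundary problems and applications to the Bellman equation in 2D. {\em Arch. Ration. Mech. Anal.}, 228:477--493, 2018.

\bibitem{CDV} L.~A. Caffarelli, L.~Duque, and H.~Vivas. The two membranes problem for fully nonlinear operators. arXiv:1708.09420, 2017.

\bibitem{CH} L.~A. Caffarelli and Q.~Huang. Estimates in the generalized Campanato--John--Nirenberg spaces for fully nonlinear elliptic equations. {\em Duke Math. J.}, 118:1--17, 2003.

\bibitem{DS} D.~De~Silva and O.~Savin. Lipschitz regularity of solutions to two-phase free boundary problems. {\em Int. Math. Res. Not. IMRN}, pages 2204--2222, 2019.

\bibitem{FR} X.~Fern\'andez-Real and X.~Ros-Oton. {\em Regularity theory for elliptic PDE}. EMS Press, Berlin, 2022.

\bibitem{FS} A.~Figalli and H.~Shahgholian. A general class of free boundary problems for fully nonlinear elliptic equations. {\em Arch. Ration. Mech. Anal.}, 213:269--286, 2014.

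\bibitem{GT} D.~Gilbarg and N.~S. Trudinger. {\em Elliptic partial differential equations of second order}. Springer-Verlag, Berlin, 2001.

\bibitem{HPRS} G.~Huaroto, E.~A. Pimentel, G.~C. Rampasso, and A.~\'Swi\k{e}ch. A fully nonlinear degenerate free transmission problem. arXiv preprint, 2020.

\bibitem{IM} E.~Indrei and A.~Minne. Regularity of solutions to fully nonlinear elliptic and parabolic free boundary problems. arXiv:1403.4300, 2014.

\bibitem{IMN} E.~Indrei, A.~Minne, and L.~Nurbekyan. Regularity of solutions in semilinear elliptic theory. {\em Bull. Math. Sci.}, 7:177--200, 2017.

\bibitem{Klee} V.~Klee. Some new results on smoothness and rotundity in normed linear spaces. {\em Math. Ann.}, 139:51--63, 1959.

\bibitem{LP} K.-A. Lee and J.~Park. The regularity theory for the double obstacle problem for fully nonlinear operator. arXiv:1805.02806, 2018.

\bibitem{Lin} F.-H. Lin. Second derivative $L^p$-estimates for elliptic equations of nondivergent type. {\em Proc. Amer. Math. Soc.}, 96:447--451, 1986.

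\bibitem{Nir} L.~Nirenberg. On nonlinear elliptic partial differential equations and H\"older continuity. {\em Comm. Pure Appl. Math.}, 6:103--156, 1953.

\bibitem{PS} E.~A. Pimentel and M.~S. Santos. Fully nonlinear free transmission problems. {\em Interfaces Free Bound.}, 25, 2023.

\bibitem{Shah} H.~Shahgholian. $C^{1,1}$ regularity in semilinear elliptic problems. {\em Comm. Pure Appl. Math.}, 56:278--281, 2003.

\bibitem{SUW} H.~Shahgholian, N.~N. Uraltseva, and G.~S. Weiss. The two-phase membrane problem: regularity of the free boundaries in higher dimensions. {\em Int. Math. Res. Not. IMRN}, 2007.

\bibitem{Ural} N.~N. Uraltseva. Two-phase obstacle problem. {\em J. Math. Sci. (New York)}, 106:3073--3077, 2001.

\bibitem{Weiss} G.~S. Weiss. An obstacle-problem-like equation with two phases: pointwise regularity of the solution and an estimate of the Hausdorff dimension of the free boundary. {\em Interfaces Free Bound.}, 3:121--128, 2001.

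\end{thebibliography}

\end{document}
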